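\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{L^2_{t,x}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Global Solutions of the Evolutionary Faddeev Model Without Spatial Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Faddeev model for maps from $\R^{1+2}$ to $\mathbb S^2$. For every $s>3$, we prove that data whose first derivatives are small in $H^{s-1}(\R^2)$ give rise to a global solution. Its Sobolev norm stays bounded, and it scatters in a moving frame. No support condition, weight or symmetry is assumed. Smallness is needed only for a product of norms with the critical scaling.
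\end{abstract}

\section{Introduction}

We use coordinates $(t,x)=(x^0,x^1,x^2)$ and the metric ${\rm diag}(1,-1,-1)$ on $\R^{1+2}$, and write $\p=(\p_t,\nabla)$. Greek indices run over $0,1,2$ and Latin indices over $1,2$. The Faddeev model \cite{Fad} for a map $\n:\R^{1+2}\to\mathbb S^2$ is given by the density
$$\mathcal L(\n)=\frac12\p_\alpha\n\cdot\p^\alpha\n-\frac14(\p_\alpha\n\wedge\p_\beta\n)\cdot(\p^\alpha\n\wedge\p^\beta\n).$$
Its critical points solve the quasilinear wave system
\begin{equation}\label{Fad}
\n\wedge\Box\n-\iota\,\p_\alpha\big(\n\cdot[\p^\alpha\n\wedge\p^\beta\n]\big)\p_\beta\n=0
\end{equation}
with $\iota=1$. In \cite{LLZ} the system is printed with $\iota=-1$. We treat both signs.

Lei, Lin and Zhou \cite{LLZ} obtained global solutions for compactly supported data that are small in $H^{11}\times H^{10}$. Their proof uses Klainerman's vector fields, so its smallness threshold depends on the support. Dong and Lei \cite{DL} allowed non-compact support, for data small in weighted norms. For equivariant maps, small data in critical Besov spaces were treated by Geba, Nakanishi and Zhang \cite{GNZ}, and large data by Creek \cite{Cr} and Geba and Grillakis \cite{GG}. Special families of large solutions are studied in \cite{LZZ,LWW}.

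For quasilinear waves in three dimensions, see \cite{GLY,ZZ} for recent results under weak decay or angular regularity assumptions. Nonlocalized data for gravity waves are treated in \cite{IPT}. We know of no global result for \eqref{Fad} in an unweighted Sobolev space without symmetry. The purpose of this paper is to prove one, in the whole range $s>3$ of the classical local theory.

\begin{thm}\label{main}
Let $s>3$ and $\iota=\pm1$. There are $\epsilon_0,C>0$, depending only on $s$, with the following property. Let $\n_0:\R^2\to\mathbb S^2$ and $\n_1:\R^2\to\R^3$ satisfy $\n_0\cdot\n_1=0$, $(\n_1,\nabla\n_0)\in H^{s-1}$ and
\begin{equation}\label{small}
\|(\n_1,\nabla\n_0)\|_{L^2}^{s-2}\,\|(\n_1,\nabla\n_0)\|_{H^{s-1}}\le\epsilon_0 .
\end{equation}
Then \eqref{Fad} has a unique global solution with $(\n,\p_t\n)(0)=(\n_0,\n_1)$ and $\p\n\in C(\R;H^{s-1})$. It satisfies $\p\n\in L^4_tL^\infty_x$ and
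$$\sup_{t\in\R}\|\p\n(t)\|_{H^{s-1}}\le C\|\p\n(0)\|_{H^{s-1}}.$$
Moreover, there are an orthonormal frame $(\e_1,\e_2)$ of $T_{\n}\mathbb S^2$ and complex solutions of $\Box\varphi_\pm=0$ such that
$$\lim_{t\to\pm\infty}\|\p\n\cdot(\e_1+i\e_2)-\p\varphi_\pm\|_{H^{s-1}}=0.$$
\end{thm}

In particular, the theorem of \cite{LLZ} holds with a threshold independent of the support, and with $H^{11}$ replaced by any $H^s$, $s>3$. The map $\n_0$ need not have a limit at infinity.

\begin{rem}
The power $s-2$ in \eqref{small} is the largest one compatible with hyperbolicity. The system is not hyperbolic at a point where $|\p_t\n|=2$ (if $\iota=1$) or $|\p_1\n|=2$ (if $\iota=-1$) and the other first derivatives vanish; compare \cite{Wong}. Such data can be concentrated at a small scale $r$, and the two norms in \eqref{small} then have sizes $r$ and $r^{2-s}$. We do not reach the range $2<s\le3$, where we know of no local theory without symmetry.
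\end{rem}

There are two difficulties. First, for slowly varying data the problem is essentially that of wave maps with small energy, solved by Tataru \cite{Tat} and Tao \cite{Tao}. A renormalization is therefore needed. Second, the quasilinear term loses a derivative in the perturbative spaces. No decay rate is available to close an energy estimate in the usual way.

Theorem \ref{main} will follow from the next \textit{a priori} estimates. The norms are defined in section 2: $\F$ measures energy flux, and $\N$ is the size of the null forms.

\begin{thm}\label{apriori}
Let $\psi$ be the derivative of a smooth solution on $[0,T]$, written in the frame of Lemma \ref{gauge}, and let $(c_\lambda)$ satisfy \eqref{env}. Suppose that $\|\psi(0)\|_{L^2}\le\epsilon_*$ and $\|\psi_\lambda(0)\|_{L^2}\le\epsilon_*c_\lambda$ for $\lambda\ge1$, with $\epsilon_*$ small. Then, for $\epsilon=C_1\epsilon_*$ and all dyadic $1\le\mu\le\lambda$,
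\begin{equation}\label{E}
\begin{cases}
\|\psi\|_{U^2}\le\epsilon,\qquad\|\psi_\lambda\|_{U^2}\le\epsilon\lambda c_\lambda,\\
\|\psi_\lambda\|_{\F}\le\epsilon c_\lambda,\\
\sup_{y\in\R^2}\|\N(\psi^y_\mu,\psi_\lambda)\|_{\LL}\le\epsilon^2\mu c_\mu c_\lambda .
\end{cases}
\end{equation}
The constant $C_1$ and the smallness threshold do not depend on $T$.
\end{thm}

The first line loses a derivative and the second does not. To connect them we use bounded functions that increase along causal curves. These play the role of Alinhac's ghost weights \cite{Al}, but they are built from the solution. If such a function is taken as the time variable, the whole evolution lasts a bounded time. Duhamel's formula in this variable (Theorem \ref{fol}) halves the loss of derivatives, which is exactly what $s>3$ requires.

Several other ingredients come from the theory of wave maps. Pairing plane waves with energy flux goes back to \cite{Tat}; see also \cite{KRT}. Candy and Herr \cite{CH} obtained bilinear and product estimates in $U^2$ and $V^2$ from bilinear restriction theory. Lemmas \ref{bil} and \ref{mult} are variants of these, which we prove directly. Our frame is a version of the gauge of \cite{Tao}, from which we also take frequency envelopes. Splitting $\psi$ into a gradient and a better remainder follows Krieger \cite{Kr}.

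Section 2 contains the linear estimates. In section 3 we construct the frame, deduce Theorem \ref{main} from Theorem \ref{apriori}, and treat the first line of \eqref{E}. The other two lines are proved in section 4.

\section{Preliminaries and Estimates for the Linear Dirac Equation}

Frequencies range over $2^{\mathbb Z}$, and $f_\lambda=P_\lambda f$ is the spatial Littlewood--Paley piece. We set $f^y(t,x)=f(t,x-y)$ and $K_\mu(x)=\mu^2\la\mu x\ra^{-4}$. An \emph{average} is an integral against a complex measure of mass $O(1)$. Space-time integrals and the norms $L^pL^r=L^p_tL^r_x$ are taken over $[0,T]\times\R^2$, or over $\R^{1+2}$ for free waves. No implicit constant depends on $T$.

Fields $z,w$ take values in $\mathbb C^{2\times2}$, with $\la z,w\ra=\frac12{\rm tr}(w^*z)$. Let
$$\Gamma^0=I,\quad\Gamma^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\Gamma^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\Gamma(a)=a_\alpha\Gamma^\alpha .$$
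We identify a covector $b$ with the symmetric matrix $b_0-b_j\Gamma^j$. With $a\cdot b=a_\alpha b^\alpha$ and $(a\wedge b)_{\alpha\beta}=a_\alpha b_\beta-a_\beta b_\alpha$, we have
\begin{equation}\label{cl}
\Gamma(a)b=a\cdot b-(a\wedge b)_{0j}\Gamma^j-(a\wedge b)_{12}\Gamma^1\Gamma^2 .
\end{equation}
Put $\D=\Gamma^\alpha\p_\alpha$, and $\D_A=\D+i\Gamma(A)$ for real $A$. A \emph{free wave} is a solution $S(t)f$ of $\D z=0$ with $f\in L^2$. An \emph{$A$-wave} is an $L^2$ solution of $\D_Az=0$. Both evolutions are unitary.

For real covectors, $e\le e'$ means $\Gamma(e'-e)\ge0$. The current $j^\alpha[z]=\la\Gamma^\alpha z,z\ra$, with its index lowered, satisfies $j[z]\ge0$. By Cauchy--Schwarz,
\begin{equation}\label{conv}
j[k*z]\le\|k\|_{L^1}\,|k|*j[z]\quad\text{for scalar kernels }k.
\end{equation}
Define $\N(z,w)=(j[z]\cdot j[w])^{1/2}$. A direct computation gives
$$\N(z,w)^2=\frac12\sum\det(\xi,\eta)^2,$$
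where $\xi$ and $\eta$ run over the real and imaginary parts of the columns of $z$ and $w$. A \emph{null form} $N(z,w)$ is a combination of these determinants with constant scalar or matrix coefficients. Examples are $\Gamma(a)w$, $a\cdot b$ and $a\wedge b$. Null forms are preserved when an argument is conjugated, or multiplied on the right by a constant matrix. The Pl\"ucker identity gives
\begin{equation}\label{pl}
\N(a,b)\N(z,w)\ls\N(a,z)\N(b,w)+\N(a,w)\N(b,z).
\end{equation}

A \emph{time function} is a bounded Lipschitz function with $dq\ge0$, that is, $\p_tq\ge|\nabla q|$. It is \emph{standard} if $0\le q\le1$ and $|\nabla q|\le1$. Set
$$\|z\|_\F^2=\sup_{q\ {\rm standard}}\iint dq\cdot j[z].$$
Taking $q=q(t)$ shows that $\|z\|_{L^\infty L^2}\le\|z\|_\F$. We shall use the energy identity
\begin{equation}\label{en}
\p_\alpha j^\alpha[z]=2\re\la\D_Az,z\ra
\end{equation}
and the elementary inequality
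\begin{equation}\label{tl}
\p_tq\,|z|^2\le2\,dq\cdot j[z]\quad\text{where }\p_tq\ge2|\nabla q|.
\end{equation}
By \eqref{en}, every $A$-wave and every time function satisfy
\begin{equation}\label{flux}
\iint dq\cdot j[z]\le(\sup q-\inf q)\|z(0)\|_{L^2}^2 .
\end{equation}

The space $U^p$ is generated by the atoms $\sum_I1_I(t)S(t)f_I$, where the intervals $I$ are disjoint and $\sum\|f_I\|_{L^2}^p\le1$. The norm $\|w\|_{V^2}$ is $\|w\|_{L^\infty L^2}$ plus the $2$-variation of $S(-t)w(t)$ in $L^2$. We always take right-continuous representatives. Let $\|f\|_{DU^2}=\sup\{|\iint\la f,w\ra|:\|w\|_{V^2}\le1\}$. We use the following standard facts \cite{HHK,CH}.
\begin{itemize}
\item $U^2\subset V^2\subset U^p$ for $p>2$, and $\sum_\lambda\|z_\lambda\|_{U^2}^2\ls\|z\|_{U^2}^2$.
\item $\|z\|_{U^2}\ls\|z(0)\|_{L^2}+\|\D z\|_{DU^2}$ if $\D z\in L^1L^2$.
\item $\|z\|_X^2\ls\sum_I\|1_Iz\|_X^2$ for $X=U^2,V^2$ and any partition into intervals.
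\item The part of $S(-t)w$ at temporal frequencies $\gtrsim l$ is $O(l^{-1/2}\|w\|_{V^2})$ in $\LL$.
\end{itemize}

For a covector field $e\ge0$, let $[e]_I$ be the supremum of $\int_I(e_0+e_j\dot\gamma^j)(t,\gamma(t))dt$ over all $1$-Lipschitz curves $\gamma$. We omit $I$ when it is the whole interval.

\begin{lem}\label{curve}
If $e\ge0$ is bounded and uniformly Lipschitz in $x$, and $I$ is bounded, there is a time function on $I\times\R^2$ with $dq\ge e$ and $0\le q\le[e]_I$.
\end{lem}
\begin{proof}
Let $q(t,x)$ be the supremum of the above integral over curves ending at $(t,x)$. Translating and shortening curves shows that $q$ is Lipschitz. Appending a segment with velocity $|v|\le1$ gives $\p_tq+v\cdot\nabla q\ge e_0+e_jv^j$.
\end{proof}

\begin{lem}\label{tf}
Let $z\in U^2$.

(a) For each $\mu>0$ there is a time function $q\ge0$ with $K_\mu*j[z]\le dq$ and $q+\mu^{-1}|\nabla q|\ls\mu\|z\|_{U^2}^2$.

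(b) $\|z\|_\F+\|hz\|_{V^2}\ls\|z\|_{U^2}$ if $h$ is a pointwise limit of time functions with values in $[0,1]$.
\end{lem}
\begin{proof}
(a) Let $\Pi_\omega=\frac12(1+\omega_j\Gamma^j)$ for $|\omega|=1$. Up to a constant factor,
$$S(t)f=\int_{\mathbb S^1}g_\omega(x\cdot\omega-t)\,d\omega,\qquad g_\omega(u)=\int_\R e^{i\rho u}\,\Pi_\omega\hat f(\rho\omega)|\rho|\,d\rho .$$
The current of one plane wave has integral $\int(1-\dot\gamma\cdot\omega)|g_\omega(\gamma\cdot\omega-t)|^2dt\le\|g_\omega\|_{L^2}^2$ along $\gamma$. Suppose that $\hat f$ is supported in a square of side $\mu$ with $\max|\xi|=R$. Only a set of directions of measure $O(\mu/R)$ contributes. By Minkowski, Cauchy--Schwarz and Plancherel,
\begin{equation}\label{sq}
[j[Sf]]\ls\mu\|f\|_{L^2}^2 .
\end{equation}

For general $f$, decompose into such squares. Majorize $K_1$ by an integrable function with compact Fourier support. After convolution with its rescaling, only nearby squares interact, so $[K_\mu*j[Sf]]\ls\mu\|f\|_{L^2}^2$. This bound passes to atoms, and hence to $U^2$. Apply Lemma \ref{curve} and convolve the result with $K_\mu$, using $K_\mu\ls K_\mu*K_\mu$.

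(b) It suffices to treat free waves. The flux bound is \eqref{flux}. By \eqref{en}, the operators $H(t)=S(-t)h(t)S(t)$ increase with $t$, and $0\le H\le1$. Thus the increments $\Delta_iH$ over a partition satisfy $\sum\|\Delta_iHf\|^2\le\sum\la\Delta_iHf,f\ra\le\|f\|^2$.
\end{proof}

\begin{lem}\label{bil}
If $z$ is a free wave of frequency $\sim1$ and the intervals $I$ are disjoint, then
\begin{equation}\label{div}
\sum_I\sup_{\|f\|_{L^2}=1}\|\N(z,Sf)\|_{L^2(I\times\R^2)}^8\ls\|z(0)\|_{L^2}^8 .
\end{equation}
Consequently $\|\N(z_\mu,w)\|_{\LL}\ls\mu^{1/2}\|z_\mu\|_{U^2}\|w\|_{V^2}$ for all $z\in U^2$ and $w\in V^2$.
\end{lem}
\begin{proof}
Let $\|z(0)\|_{L^2}=1$. By Lemma \ref{curve} and \eqref{flux}, the supremum is at most $[j[z]]_I^4$. Choose a curve $\gamma_I$ for each $I$. Let $P$ be a smooth radial cutoff to frequency $\sim1$ with $Pz=z$, and define
$$R_If(t)=(1-\dot\gamma_I^j\Gamma^j)^{1/2}(S(t)Pf)(\gamma_I(t)),\qquad t\in I.$$
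We must bound $\sum_I\|R_Iz(0)\|_{L^2(I)}^8$. By \eqref{sq} and Bernstein, $\|R_I\|^2\ls\min(1,|I|)$.

Let $\tau\ge1$ and $\omega=x/|x|$. The kernel of $S(\tau)P^2$ has the form $k_+\Pi_\omega+k_-\Pi_{-\omega}$, and stationary phase gives
$$|k_+|\ls\tau^{-1/2}\la\tau-|x|\ra^{-2},\qquad|k_-|\ls\tau^{-3/2}.$$
Suppose that $I$ follows $J$ at distance at least $1$. For $t\in I$ and $t'\in J$, put $\tau=t-t'$, $x=\gamma_I(t)-\gamma_J(t')$ and $u=\tau-|x|$. Then $\p_tu=1-\dot\gamma_I\cdot\omega$ and $-\p_{t'}u=1-\dot\gamma_J\cdot\omega$. So the kernel of $R_IR_J^*$ is bounded by a constant times
$$\tau^{-1/2}\la u\ra^{-2}|\p_tu|^{1/2}|\p_{t'}u|^{1/2}+\tau^{-3/2}.$$
Since $u$ is monotone in each variable, Cauchy--Schwarz gives $\|R_IR_J^*\|\ls\la{\rm dist}(I,J)\ra^{-1/2}$.

Suppose that $k$ intervals have $\|R_Iz(0)\|>\eta$. Each has length $\gtrsim\eta^2$. Summing over pairs of them, duality gives
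$$k^2\eta^2\le\sum_{I,J}\|R_IR_J^*\|\ls k+\eta^{-1}k^{3/2}.$$
Hence $k\ls\eta^{-6}$, which proves \eqref{div}. H\"older's inequality now gives the last assertion for free $z$ and $w\in U^{8/3}\supset V^2$. Rescale and sum over the steps of an atom.
\end{proof}

We call a scalar function $\phi$ a \emph{$\lambda$-potential of size $b$} if $\hat\phi=m(\xi)\hat z$. Here $z$ has frequency $\sim\lambda$, $\|z\|_{U^2}\le b$, and $m(\xi)$ is a linear functional of norm $O(\lambda^{-1})$. Then $\|\phi\|_{L^\infty}\ls b$, and $\bar\phi$ is also such a potential.

\begin{lem}\label{mult}
Let $\phi$ be a $\lambda$-potential of size $1$, and let $\|v\|_{V^2},\|w\|_{V^2}\le1$.

(a) For $0<L\le\infty$, one can write $\phi w=w'+w''$ with
$$\|w'\|_{V^2}\ls\min(1,L/\lambda)^{1/20},\qquad\|w''\|_{\LL}\ls L^{-1/2}.$$

(b) If also $d\phi$ is bounded, then $|\iint\la\Gamma(d\phi)v,w\ra|\ls1$.
\end{lem}
\begin{proof}
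Rescale to $\lambda=1$. In Steps 1--3, $\phi$ comes from a free wave. Let $M(t)=S(-t)\phi(t)S(t)$, so that $M'=S(-t)\Gamma(d\phi)S(t)$. Let $M_l$ be the dyadic pieces of $M$ in temporal frequency. We identify $v,w$ with $S(-t)v,S(-t)w$, extended by zero.

\emph{Step 1.} We claim that
\begin{equation}\label{low}
\|M_l'f\|_{\LL}\ls l^{3/5}\|f\|_{L^2},\qquad l\le1 .
\end{equation}
Split $\phi$, $Sf$ and the output into half waves. Write their frequencies as $\eta=\rho_1\omega_1$, $\xi=\rho_2\omega_2$ and $\zeta=\eta+\xi=\rho_0\omega_0$, with signed $\rho_i$ as in Lemma \ref{tf}. Put
$$\Omega=\rho_0-\rho_1-\rho_2,\qquad\theta_0=|\omega_0-\omega_1|,\qquad\theta_2=|\omega_2-\omega_1|.$$
Then $|\Omega|\sim l$. The symbol is a multiple of $\rho_1\Pi_{\omega_0}\Pi_{-\omega_1}\Pi_{\omega_2}$, which has size $\theta_0\theta_2$. The identities
$$2\rho_1\Pi_{\omega_0}\Pi_{-\omega_1}\Pi_{\omega_2}=-\Omega\,\Pi_{\omega_0}\Pi_{\omega_2},\qquad\rho_0\rho_1\theta_0^2=\Omega^2-2\Omega(\rho_0-\rho_1)$$
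give $\theta_0\theta_2\ls l$ and $\theta_0^2\ls l(1+|\zeta|^{-1})$.

By Plancherel and Cauchy--Schwarz, it suffices to show that
$$\int\delta(\tau-\rho_1-\rho_2)\,\theta_0^2\theta_2^2\,d\eta\ls l^{6/5}$$
for fixed $\zeta$ and $\tau=\rho_0-\Omega$. As a function of $\eta$, $\rho_1+\rho_2$ has gradient of length $\theta_2$ and radial derivative $\pm\theta_2^2/2$. If $|\zeta|\ge l^{1/5}$, polar coordinates bound the integral by $C\int_{\theta_0\ls l^{2/5}}\theta_0^2\,d\omega_1\ls l^{6/5}$. If $|\zeta|<l^{1/5}$, orthogonality lets us first restrict $\eta$ to a square of side $l^{1/5}$. The level set is a conic, so its length in that square is $O(l^{1/5})$. The integrand with respect to arc length is $\theta_0^2\theta_2\ls l$. This proves \eqref{low}.

\emph{Step 2.} The derivative $M_l^{(k)}$ is $l^{k-1}$ times an average of time translates of $M'$. Consider the numbers $\sup_{\|f\|=1}\|M_l^{(k)}f\|_{L^2(I\times\R^2)}$ for disjoint $I$. By \eqref{div} they are $O(l^{k-1})$ in $\ell^8$. By \eqref{low} they are $O(l^{k-1}l^{3/5})$ in $\ell^\infty$. Interpolate to $\ell^{96}$ and use $V^2\subset U^{96/47}$. With $g_l=\min(l^{1/20},l^{-1/2})$, we obtain
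\begin{equation}\label{Ml}
\|M_l^{(k)}w\|_{\LL}\ls l^{k-1/2}g_l,\qquad\|M_l^{(k)}(t)\|_{L^2\to L^2}\ls l^kg_l .
\end{equation}
The second bound follows from the first by Bernstein's inequality in time. The adjoints obey the same bounds. Also $M=\sum_lM_l$, since $\|\phi(t)\|_{L^\infty}\to0$ as $|t|\to\infty$.

\emph{Step 3.} Cut time into intervals of length $1/l$. Let $\tilde w$ be the step function equal to $w$ at their left endpoints. On each interval, $M_l$ has norm and total variation $O(g_l)$. Square summing over the intervals gives
$$\|M_l(w-\tilde w)\|_{V^2}\ls g_l,\qquad\|M_l\tilde w\|_{V^2}^2\ls l\|M_l\tilde w\|_{\LL}^2+l^{-1}\|M_l'\tilde w\|_{\LL}^2\ls g_l^2 .$$
So (a) holds with $w'=\sum_{l\le L}M_lw$.

The integral $\int\la M_l'v,w\ra dt$ vanishes if both $v$ and $w$ have temporal frequency $\ll l$. Put the factor of temporal frequency $\gtrsim l$ in $\LL$ and apply \eqref{Ml} to the other. The result is $O(g_l)$, which gives (b).

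\emph{Step 4.} Let $\phi=\sum1_I\phi_I$ come from an atom, with $\phi_I$ of size $b_I$. Part (a) follows by square summing. For (b), mollify $S(-t)v$ and $S(-t)w$ in time and integrate by parts before decomposing into atoms. We must then bound $\sum_I\beta_I(v,w)$, where
$$\beta_I(v,w)=\int_I\int\phi_I\big(\la\D v,w\ra+\la v,\D w\ra\big).$$
Integrating by parts again, Step 3 gives $|\beta_I(v,w)|\ls b_I\|1_Iv\|_{V^2}\|1_Iw\|_{V^2}$. Let $v_I,w_I$ be the free waves that agree with $v,w$ at the left endpoint of $I$. Then
$$\beta_I(v,w)=\beta_I(v-v_I,w)+\beta_I(v_I,w-w_I).$$
The $V^2$ norms of $1_I(v-v_I)$ and $1_I(w-w_I)$ are square summable, and (b) follows.
\end{proof}

The next estimates rest on the improved Strichartz inequality of Klainerman and Tataru \cite{KT}.

\begin{lem}\label{str}
Let $u$ be a $\nu$-potential of size $\nu$, and let $\lambda_*=\min(\lambda,\mu,\nu)$. Then $\|u\|_{L^4L^\infty}\ls\nu^{3/4}$ and, for $\frac1p=\frac1r+\frac14$,
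\begin{align*}
\|P_\lambda(f_\mu u)\|_{L^rL^2}&\ls\lambda_*\|f_\mu\|_{L^rL^2},\\
\|P_\lambda(f_\mu u)\|_{L^pL^2}&\ls\lambda_*^{1/2}\nu^{1/4}\|f_\mu\|_{L^rL^2}.
\end{align*}
The same holds for $f$ in place of $f_\mu$, with $\lambda_*=\min(\lambda,\nu)$.
\end{lem}
\begin{proof}
On a frequency square of side $\lambda_*$ in $|\xi|\sim\nu$, the wave kernel is $O(\lambda_*\nu^{1/2}|t|^{-1/2})$. By $TT^*$ and the Hardy--Littlewood--Sobolev inequality, the $L^4L^\infty$ norms of the pieces of $u$ on these squares have $\ell^2$ sum $O(\lambda_*^{1/2}\nu^{1/4})$. Now use orthogonality and the inequalities of H\"older and Bernstein.
\end{proof}

For a complex covector field $C$, define
$$\|C\|_\M=\|C\|_{L^2L^\infty}+\sup_{\|v\|_{V^2},\|w\|_{V^2}\le1}\Big|\iint\la\Gamma(C)v,w\ra\Big|.$$
If $\|A\|_\M$ is small, then
\begin{equation}\label{mag}
\|z\|_{U^2}\ls\|z(0)\|_{L^2}+\|\D_Az\|_{DU^2}.
\end{equation}
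For dyadic $\lambda\ge1$, we call $z$ \emph{$(\lambda,m)$-adapted} if $\|z\|_\F\le m$ and $\D_Az=f+f'$ for some real $A$ with $\|A\|_\M$ small. Here $f,f'\in L^1L^2$, $\|f'\|_{DU^2}\le m$, and for some standard $q$ and every matrix $w$,
\begin{equation}\label{ad}
|\la f,w\ra|\le G\,(dq\cdot j[w])^{1/2}\ \text{ pointwise},\qquad\|G\|_{\LL}\le\lambda m .
\end{equation}
This property is invariant under translation and conjugation. The source $f$ has size $\lambda m$. The next theorem shows that, in local quadratic expressions, $z$ nevertheless behaves like a free wave of size $\lambda^{1/2}m$.

\begin{thm}\label{fol}
Let $z$ be $(\lambda,m)$-adapted.

(a) If $z'$ is $(\lambda',m')$-adapted and $h$ is a time function with values in $[0,1]$, then
$$\Big|\iint h\la\Gamma(C)z,z'\ra\Big|\ls(\lambda+\lambda')\,mm'\|C\|_\M .$$

(b) If $z$ has frequency $\ls\lambda$ and $h$ is standard, there is a time function $Q$ with
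$$0\le Q\le1,\qquad|\nabla Q|\le\lambda,\qquad|\nabla Q|\,dh\ls dQ,\qquad j[z]\ls\lambda^2m^2\,dQ .$$
\end{thm}
\begin{proof}
Add to $q$ the time function of $z'$ in case (a), and $h$ in case (b). Then \eqref{ad} persists, $0\le q\le2$ and $|\nabla q|\le2$. We first find fields $\Psi_\tau$ such that, almost everywhere,
\begin{equation}\label{rep}
z(t,x)=\Psi_{q(t,x)}(t,x),\qquad\int_{-1}^3\big(\|\Psi_\tau\|_{U^2}^2+\lambda^{-2}\|\p_\tau\Psi_\tau\|_{U^2}^2\big)d\tau\ls m^2 .
\end{equation}
The solution of $\D_Ay=f'$, $y(0)=0$, is $O(m)$ in $U^2$ and in $\F$. It can be added to every $\Psi_\tau$ afterwards, so we assume $f'=0$. Let $S_A$ be the propagator of $\D_A$, and let $\Psi_\tau$ be the $A$-wave with
$$\Psi_\tau(0)=z(0)+\int_0^TS_A(0,t)1_{\{q\le\tau\}}f\,dt .$$

Fix $J=(\tau,\tau']$ and put $\Sigma=\{q\in J\}$. An $A$-wave $W$ of unit norm has $\iint_\Sigma dq\cdot j[W]\le|J|$, by \eqref{flux} for a truncation of $q$. By duality and \eqref{ad}, for every $t$,
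\begin{equation}\label{slab}
\Big\|\int_0^tS_A(t,t')1_\Sigma f\,dt'\Big\|_{L^2}^2\le|J|\iint_\Sigma G^2 .
\end{equation}
Hence $\int\|\p_\tau\Psi_\tau(0)\|_{L^2}^2d\tau\le\lambda^2m^2$.

Let $\eta$ decrease linearly from $1$ to $0$ across $J$ and be constant on each side. The mean of $\Psi_\tau(0)$ over $J$, paired with $W(0)$, equals
$$\int\la z,W\ra\Big|_{t=0}+\iint\eta(q)\la f,W\ra=O(\|z\|_{L^\infty L^2})+\frac1{|J|}\iint_\Sigma\la\Gamma(dq)z,W\ra .$$
So this mean has squared norm $\ls m^2+|J|^{-1}\iint_\Sigma dq\cdot j[z]$. Sum over a fine partition and use \eqref{mag}. This gives the bound in \eqref{rep}.

Finally,
$$\Psi_\tau(t)-z(t)=\int_t^TS_A(t,t')1_{\{q\le\tau\}}f\,dt'-\int_0^tS_A(t,t')1_{\{q>\tau\}}f\,dt'.$$
On $\Sigma$, finite speed of propagation removes the first term and lets us replace $1_{\{q>\tau\}}$ by $1_\Sigma$ in the second. Summing \eqref{slab} over a partition with mesh tending to zero, we get $z=\Psi_q$.

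(a) Represent $z'$ along the same $q$, and put $\beta_\tau=h\la\Gamma(C)\Psi_\tau,\Psi'_\tau\ra$. For $-1<\tau_0<0$,
$$h\la\Gamma(C)z,z'\ra=\beta_{\tau_0}+\int_{\tau_0}^31_{\{q>\tau\}}\p_\tau\beta_\tau\,d\tau .$$
Integrate in $(t,x)$ and in $\tau_0$. Lemma \ref{tf}(b) applies to $h$ and to $h1_{\{q>\tau\}}$, so \eqref{rep} gives the claim.

(b) For $0\le k<2\lambda$, let $I_k=[k/\lambda,(k+1)/\lambda]$ and $\eta_k(\tau)=\la\lambda\tau-k\ra^{-2}$. Put
\begin{align*}
e_k&=\int_{I_k}\big(\lambda j[\Psi_\tau]+\lambda^{-1}j[\p_\tau\Psi_\tau]\big)d\tau,\\
m_k^2&=\int_{I_k}\big(\lambda\|\Psi_\tau\|_{U^2}^2+\lambda^{-1}\|\p_\tau\Psi_\tau\|_{U^2}^2\big)d\tau .
\end{align*}
Then $\sum m_k^2\ls\lambda m^2$. Sobolev's inequality in $\tau$ gives $j[z]\ls e_k$ where $q\in I_k$. Since $z$ has frequency $\ls\lambda$ and $|\nabla q|\le2$, \eqref{conv} yields
$$j[z]\ls\sum_k\eta_k(q)\,K_\lambda*e_k .$$
By Lemma \ref{tf}(a), $K_\lambda*e_k\le dq_k$ with $q_k\ge0$ and $q_k+\lambda^{-1}|\nabla q_k|\ls\lambda m_k^2$. For a large constant $C_2$, set
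$$\tilde Q=\sum_k\Big(\eta_k(q)q_k+C_2\lambda^2m_k^2\int_{-\infty}^q\eta_k\Big).$$
Because $|\eta_k'|\ls\lambda\eta_k$,
$$d\tilde Q\ge\sum_k\eta_k(q)\big(dq_k+\lambda^2m_k^2\,dq\big),\qquad|\nabla\tilde Q|\ls\sum_k\eta_k(q)\lambda^2m_k^2\ls\lambda^3m^2 .$$
Also $0\le\tilde Q\ls\lambda^2m^2$ and $dq\ge dh$. Take $Q$ to be a small constant times $(\lambda m)^{-2}\tilde Q$.
\end{proof}

\section{Proof of Theorem \ref{main}}

With $J^\beta=\p_\alpha(\n\cdot[\p^\alpha\n\wedge\p^\beta\n])$, equation \eqref{Fad} is equivalent to
$$\Box\n+(\p_\alpha\n\cdot\p^\alpha\n)\n+\iota J^\beta\,\n\wedge\p_\beta\n=0 .$$
This system propagates $|\n|=1$. Its principal coefficients are symmetric matrices, and it is symmetric hyperbolic in $(\n,\p\n)$ when $|\p\n|$ is small. Put $\sigma=s-1>2$. The classical theory \cite{Kato,HKM,Tay} gives local existence, uniqueness and continuous dependence for $\p\n\in H^\sigma$. The solution continues, and keeps any higher regularity, as long as $\p\n$ stays bounded in $H^\sigma$ and small in $L^\infty$.

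We may assume $\p\n(0)\ne0$. Let
$$\Lambda=\big(\|\p\n(0)\|_{H^\sigma}/\|\p\n(0)\|_{L^2}\big)^{1/\sigma}\ge1,\qquad\kappa=\Lambda^{-2},$$
and replace $\n$ by $\n(t/\Lambda,x/\Lambda)$. Then \eqref{small} gives $\Lambda\|\p\n(0)\|_{H^\sigma}\ls\epsilon_0^{1/\sigma}$. For an oriented tangent frame $\e=\e_1+i\e_2$, put
$$\psi_\alpha=\Lambda\,\p_\alpha\n\cdot\e,\qquad A_\alpha=\p_\alpha\e_1\cdot\e_2,\qquad D_\alpha=\p_\alpha+iA_\alpha.$$
From now on $F_{\alpha\beta}=\im(\bar\psi_\alpha\psi_\beta)$ and $J^\beta=\p_\alpha F^{\alpha\beta}$. The equations become
\begin{equation}\label{sys}
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad dA=-\kappa F,\qquad D^\alpha\psi_\alpha=\Theta:=-i\iota\,J\cdot\psi .
\end{equation}
By \eqref{cl}, $\D_A\psi=\Theta I$. All estimates below are uniform in $0<\kappa\le1$.

Write $f_{(\nu)}=f_{<\nu}+\frac12f_\nu$, and define
$$\phi_\nu=\Delta^{-1}\p_kP_\nu\psi_k,\qquad B^{(\nu)}=-\kappa\im\big(\bar\phi_\nu\,d\phi_{(\nu)}\big),\qquad B=\sum_\nu B^{(\nu)}.$$
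Only the pieces $\phi_\nu$ and the derivatives of $\phi=\sum\phi_\nu$ will be used. Note that $(dB)_{\alpha\beta}=-\kappa\im(\p_\alpha\bar\phi\,\p_\beta\phi)$.

\begin{lem}\label{gauge}
Suppose that $\p\n\in C^\infty_tH^\infty$ and that $\Lambda\|\p\n(t)\|_{H^\sigma}$ is small on a time interval. Then there is a smooth frame with $\p_k(A_k-B_k)=0$. It is $O(1)$ in the uniformly local space $H^\sigma_{ul}$, so that $\|\psi(t)\|_{H^\sigma}\sim\Lambda\|\p\n(t)\|_{H^\sigma}$. The fields $\chi=\psi-d\phi$ and $E=A-B$ satisfy
\begin{equation}\label{ell}
\begin{aligned}
\chi_\alpha&=-i\Delta^{-1}\p_k(A\wedge\psi)_{k\alpha},\\
E_\alpha&=-\kappa\Delta^{-1}\p_k\im(\bar\chi_k\psi_\alpha+\p_k\bar\phi\,\chi_\alpha).
\end{aligned}
\end{equation}
On compact time intervals, $A$ and its derivatives are bounded, and $\chi$ is bounded in $\dot H^m$ for each $m\ge\frac12$.
\end{lem}
\begin{proof}
The form $A^c_\alpha=-\kappa\Delta^{-1}\p_kF_{k\alpha}$ lies in $L^4\cap L^\infty$ and satisfies $dA^c=-\kappa F$. Hence it is the connection of a frame $\e^c$. The equation $\nabla\e^c=-(\nabla\n\cdot\e^c)\n-iA^c\e^c$ bounds $\e^c$ in $H^\sigma_{ul}$.

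We look for $\psi=e^{-ig}\psi^c$ and $A=A^c+dg$, with $g=\Delta^{-1}\p_kB_k=:\mathcal G(\psi,\psi)$. The symmetric real bilinear map $\mathcal G$ involves only spatial components, and
$$\|P_\lambda\mathcal G(u_\mu,v_\nu)\|_{L^2}\ls\frac{\min(\lambda,\mu,\nu)}{\lambda\max(\mu,\nu)}\|u_\mu\|_{L^2}\|v_\nu\|_{L^2}.$$
So $\mathcal G$ maps $L^2\times L^2$ to $\dot B^1_{2,1}\subset C_0$, and $L^2\times\dot H^{-1/2}$ to $\dot H^{1/2}\subset L^4$. Moreover, $\|\nabla\mathcal G(u,u)\|_{H^\sigma}\ls\|u\|_{L^2}\|u\|_{H^\sigma}$.

The equation for $g$ is therefore solved by contraction in $C_0$. The solution depends smoothly on $\psi^c\in L^2$ and commutes with translations, so $g$ has bounded derivatives of all orders. Moser's inequality gives
$$\|\psi\|_{H^\sigma}\ls\|\psi^c\|_{H^\sigma}(1+\|\psi\|_{L^2}\|\psi\|_{H^\sigma}).$$
Thus $\psi$ and $\nabla g$ are small in $H^\sigma$, and the new frame is bounded in $H^\sigma_{ul}$.

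Next, $\p_tg=2\mathcal G(\psi,\p_t\psi)$, where $\p_t\psi_k=D_k\psi_0-iA_0^c\psi_k-i\p_tg\,\psi_k$. The first two terms lie in $L^2\cap\dot H^{-1/2}$, because $L^{4/3}\subset\dot H^{-1/2}$. A Neumann series in $C_0\cap L^4$ gives $\p_tg\in L^4$. Hence $A\in L^4$ and $A\psi\in\dot H^{-1/2}$. The formula for $\chi$ follows from $d\psi=-iA\wedge\psi$, and it shows that $\chi,B\in\dot H^{1/2}$. Finally, $E\in L^4$ and $\Delta E_\alpha=\p_k(dE)_{k\alpha}$ give the formula for $E$.
\end{proof}

The sequence $(c_\lambda)$ in Theorem \ref{apriori} is any positive sequence with
\begin{equation}\label{env}
c_\lambda=\lambda^{-3}\ \ (\lambda<1),\qquad c_{2\lambda}\sim c_\lambda,\qquad\sum_{\nu\ge\lambda}\nu^2c_\nu\ls\lambda^2c_\lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{apriori}]
First let $\p\n(0)\in H^\infty$. Take $\epsilon_*=\|\psi(0)\|_{H^\sigma}$, $\delta=(\sigma-2)/2$ and, for $\lambda\ge1$,
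$$\lambda^\sigma c_\lambda=\lambda^{-\delta}+\epsilon_*^{-1}\sum_{\mu\ge1}\min(\lambda/\mu,\mu/\lambda)^\delta\mu^\sigma\|\psi_\mu(0)\|_{L^2}.$$
This satisfies \eqref{env}, since $\sigma>2$. As long as Lemma \ref{gauge} applies, \eqref{E} and Lemma \ref{str} give
\begin{equation}\label{fin}
\|\psi\|_{V^2}^2+\|\psi\|_{L^4L^\infty}^2+\sum_{\lambda\ge1}\lambda^{2\sigma}\|\psi_\lambda\|_{L^\infty L^2}^2\ls\epsilon_*^2 .
\end{equation}
Thus $\Lambda\|\p\n(t)\|_{H^\sigma}\ls\epsilon_*$. By continuity and time reversal, the solution is global. Undoing the scaling gives the stated bound.

For general data, mollify $\n_0$ and $\n_1$ and project back to $T\mathbb S^2$. The smooth solutions converge by continuous dependence. Their frames are bounded in $H^\sigma_{ul}$, and their connections are bounded in $L^2L^\infty$ by Lemma \ref{conn} below. So a subsequence of the frames converges locally uniformly, and \eqref{fin} passes to the limit.

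By \eqref{fin}, $S(-t)\psi(t)$ has limits $\Psi_\pm$ in $L^2$, and then in $H^\sigma$. The antisymmetric part of $S(t)\Psi_\pm$ is a sum of two half waves and tends to zero in $L^2$, so it vanishes. Hence $S(t)\Psi_\pm$ is a covector field. By \eqref{cl} it is closed and divergence free, so it equals $d\varphi_\pm$ with $\Box\varphi_\pm=0$.
\end{proof}

We prove Theorem \ref{apriori} by a bootstrap. From now on, assume \eqref{E} on $[0,T]$, with $\epsilon_*\le\epsilon\ll1$. We shall show that
\begin{equation}\label{imp}
\text{\eqref{E} holds with $\epsilon$ replaced by }\epsilon'=C(\epsilon\epsilon_*+\epsilon^3)^{1/2}.
\end{equation}
This is enough. Indeed, $c_\lambda$ decays at most polynomially. By smoothness there is a $\tau>0$ such that $\|\D\psi\|_{L^1L^2}\le\epsilon_*$ and $\|\D\psi_\lambda\|_{L^1L^2}\le\epsilon_*c_\lambda$ on every subinterval of length $\tau$. By Lemmas \ref{tf}(b) and \ref{bil}, \eqref{E} holds on $[0,\tau]$ with constant $C\epsilon_*$. In the same way it extends from $[0,T]$ to $[0,T+\tau]$ with constant $C\epsilon'$. If $C_1$ is large and $\epsilon=C_1\epsilon_*$ is small, both constants are at most $\epsilon$, and we can iterate.

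We record some consequences of \eqref{E}. Let
$$\|f\|_{\HH^p}=\|f\|_{L^pL^\infty}+\sup_\lambda c_\lambda^{-1}\|f_\lambda\|_{L^pL^2},$$
and define $\HH^p_-$ with $\la\lambda\ra c_\lambda$ in place of $c_\lambda$. Both scales obey the product rule
\begin{equation}\label{tame}
\|fg\|_{\HH^p}\ls\|f\|_{\HH^{p_1}}\|g\|_{L^{p_2}L^\infty}+\|f\|_{L^{p_3}L^\infty}\|g\|_{\HH^{p_4}},
\end{equation}
where $\frac1p=\frac1{p_1}+\frac1{p_2}=\frac1{p_3}+\frac1{p_4}$. By Bernstein's inequality and Lemma \ref{str},
$$\|(\psi,\nabla\phi)\|_{\HH^\infty\cap L^4L^\infty}+\|\nabla\psi\|_{L^\infty}\ls\epsilon .$$

Next, set
$$\N_*(w)=\sum_\mu\big(\N(\psi_\mu,w)+\mu^{-1}\N(\nabla\psi_\mu,w)\big).$$
Let $m_\mu=\mu^{1/2}$ for $\mu<1$ and $m_\mu=\mu^2c_\mu$ for $\mu\ge1$, so that $\sum m_\mu\ls1$. Lemma \ref{tf}(a), applied to $\psi_\mu$, gives time functions with $q_\mu+|\nabla q_\mu|\ls\epsilon^2m_\mu^2$. A small multiple $q_*$ of $\epsilon^{-2}\sum m_\mu^{-1}q_\mu$ is then standard. (It is Lipschitz in $t$ because $\psi$ is smooth.) By \eqref{conv}, Cauchy--Schwarz and Lemma \ref{bil},
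\begin{equation}\label{Ns}
\N_*(w)^2\ls\epsilon^2dq_*\cdot j[w],\qquad\|\N_*(w)\|_{\LL}\ls\epsilon\min(\|w\|_\F,\|w\|_{V^2}).
\end{equation}
Placing the factor of higher frequency in $\F$, we obtain
\begin{equation}\label{NN}
\|N(\psi,\psi)\|_{\LL\cap\HH^2}+\|N(\psi,\nabla\psi)\|_{\LL\cap\HH^2_-}\ls\epsilon^2 .
\end{equation}

\bigskip
\noindent\textbf{Estimates for the connection}

\begin{lem}\label{conn}
We have $\|A\psi\|_{\HH^2}+\|\chi\|_{\HH^2}\ls\epsilon^3$. For a suitable splitting $A=A'+A''$, the following quantities are $O(\epsilon^2)$:
\begin{gather*}
\|A'\|_{\HH^4\cap L^2L^\infty},\qquad\|A''\|_{\HH^2},\qquad\|E\|_{L^1L^\infty},\qquad\sup_{\lambda\gtrsim1}c_\lambda^{-1}\|E_\lambda\|_{L^{4/3}L^2},\\
\|A\|_\M,\qquad\sum_\nu\la\nu\ra\|B^{(\nu)}\|_\M,\qquad\sup_\nu\big(\|\psi_kd\phi_{(\nu)}\|_\M+\|\psi_kd\bar\phi_{(\nu)}\|_\M\big).
\end{gather*}
\end{lem}
\begin{proof}
Let $\|f\|_{Y^p_r}$ be the $\ell^r$ norm of $\lambda^{1/p}\|f_\lambda\|_{L^pL^2}$. The quantity $X=\|\chi\|_{Y^2_2}+\|\chi\|_{Y^{4/3}_2}$ is finite by Lemma \ref{gauge}.

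Consider $\lambda^{-1}P_\lambda(f_\mu u_\nu)$ with $u=\psi$ or $\nabla\phi$. Lemma \ref{str} bounds it by $\|\psi_\nu\|_{U^2}$, times the norm of $f_\mu$, times the factor in the table:
$$\begin{array}{l|ccc}
&\nu\ls\mu\sim\lambda&\mu\ls\nu\sim\lambda&\lambda\ls\mu\sim\nu\\\hline
Y^2\to Y^2&\nu/\lambda&(\mu/\lambda)^{1/2}&(\lambda/\mu)^{1/2}\\
Y^2\to Y^{4/3}&(\nu/\lambda)^{3/4}&1&(\lambda/\mu)^{1/4}\\
Y^{4/3}\to L^1L^\infty&(\nu/\lambda)^{3/4}&(\mu/\lambda)^{1/4}&(\lambda/\mu)^{1/2}
\end{array}$$
For the middle entry of the last row, use $L^{4/3}L^\infty\times L^4L^\infty$. Summing, and using \eqref{ell},
$$\|E\|_{Y^2_1}+\|E\|_{L^1L^\infty}\ls\epsilon X,\qquad\||\nabla|^{-1}(E\psi)\|_{Y^2_2\cap Y^{4/3}_2}\ls\epsilon^2X .$$

Put $b_\mu=\|\psi_\mu\|_{U^2}+\mu^{1/2}\|\chi_\mu\|_{\LL}$. Since $d\phi=\psi-\chi$, Lemma \ref{bil} and Bernstein give
\begin{equation}\label{dphi}
\|\N(d\phi_\mu,w)\|_{\LL}\ls\mu^{1/2}b_\mu\|w\|_{V^2}.
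\end{equation}
Up to conjugation, $B\wedge\psi$ is a sum of terms $\phi_\nu N(d\phi_{(\nu)},\psi)$. The null form here is $O(\nu^{1/2}\epsilon(\epsilon+X))$ in $\LL$. By Lemma \ref{str}, for $p=2$ and $p=\frac43$ these terms contribute at most
$$C\epsilon(\epsilon+X)\sum_\nu\min(\lambda/\nu,\nu/\lambda)^{1/4}\|\psi_\nu\|_{U^2}$$
to $\lambda^{1/p}\|\chi_\lambda\|_{L^pL^2}$. Hence $X\ls\epsilon^2(\epsilon+X)$, and so $X\ls\epsilon^3$.

Let $A'=-\kappa\sum\im(\bar\phi_\nu\psi_{(\nu)})$ and $A''=E+\kappa\sum\im(\bar\phi_\nu\chi_{(\nu)})$. We have
\begin{gather*}
\|\phi_\nu\|_{L^\infty}+\nu\|\phi_\nu\|_{L^\infty L^2}\ls\epsilon\min(1,c_\nu),\\
\|\psi_{(\nu)}\|_{L^4L^\infty}\ls\epsilon\min(1,\nu^{3/4}),\qquad\|\chi_{(\nu)}\|_{L^2L^\infty}\ls\nu^{1/2}X .
\end{gather*}
These give the bound for $A'$, and $\|A''-E\|_{\HH^2}\ls\epsilon^4$. Use the $Y$ bounds at low frequency, and \eqref{ell} and \eqref{tame} at high frequency. We get
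\begin{gather*}
\|\chi\|_{\HH^2}\ls\epsilon^3+\|A\psi\|_{\HH^2},\qquad\|E\|_{\HH^2}\ls\epsilon^4+\epsilon\|\chi\|_{\HH^2},\\
\|A\psi\|_{\HH^2}\ls\epsilon^3+\epsilon\|E\|_{\HH^2}.
\end{gather*}
These norms are finite, so the $\HH^2$ bounds follow. Also $\|A\psi\|_{L^{4/3}L^\infty}\ls\epsilon^3$, whence $\|\chi\|_{L^{4/3}L^\infty}\ls\epsilon^3$. Then $\chi\psi$ and $\chi\nabla\phi$ are $O(\epsilon^4)$ in $\HH^{4/3}$, which bounds $E_\lambda$.

The $L^2L^\infty$ parts of the $\M$ norms follow from the bounds above. For the other parts we use
$$\Big|\iint\la\Gamma(d\phi_\mu)v,\phi'w\ra\Big|\ls\min(1,\mu/\lambda)^{1/40}\,b\,b_\mu\|v\|_{V^2}\|w\|_{V^2},$$
where $\phi'$ is any $\lambda$-potential of size $b$. To see this, apply Lemma \ref{mult}(a) to $\phi'w$, with $L=(\lambda\mu)^{1/2}$ if $\mu<\lambda$ and $L=\infty$ otherwise. Then use Lemma \ref{mult}(b) for $w'$ and \eqref{dphi} for $w''$. The same holds with $\bar\phi_\mu$.

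Now $\phi_\lambda$ is a $\lambda$-potential of size $b_\lambda$, and $P_\lambda\psi_k$ is one of size $\lambda b_\lambda$. The required sums converge because $\|b\|_{\ell^2}+\sum_\lambda\lambda b_\lambda\ls\epsilon$. Finally, $\|E\|_\M\ls\|E\|_{L^1L^\infty\cap L^2L^\infty}$.
\end{proof}

\begin{lem}\label{comm}
For $\lambda\ge1$,
$$[P_\lambda,\Gamma(A)]\psi=\sum_{\nu\gtrsim\lambda}\nu^{-1}L_\nu+f,\qquad\iint|\la f,w\ra|\ls\epsilon^3c_\lambda\min(\|w\|_\F,\|w\|_{V^2}).$$
Here $L_\nu$ is an average of terms $\Gamma(C)z$, where $\|C\|_\M\ls\epsilon^2$ and $z$ is a translate of $\psi_\nu$ or $\bar\psi_\nu$. In particular, the commutator is $O(\epsilon^3c_\lambda)$ in $DU^2$.
\end{lem}
\begin{proof}
By Lemma \ref{conn}, $P_\lambda(E\psi)$ and $E\psi_\lambda$ are $O(\epsilon^3c_\lambda)$ in $L^1L^2$, so they belong to $f$.

Let $B'=\sum_{\nu\le2^{-10}\lambda}B^{(\nu)}$. By the fundamental theorem of calculus, $[P_\lambda,\Gamma(B')]\psi$ is an average of terms $\lambda^{-1}\Gamma(\nabla B')^y\psi_\nu^{y'}$ with $\nu\sim\lambda$. Moreover,
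$$\|\nabla B'\|_\M+\lambda\|B-B'\|_\M\ls\sum_\nu\nu\|B^{(\nu)}\|_\M\ls\epsilon^2 .$$
This accounts for that commutator and for $\Gamma(B-B')\psi_\lambda$.

It remains to treat $P_\lambda(\Gamma(B^{(\nu)})\psi)$ for $\nu\gtrsim\lambda$. The covector $V^k=\nu\Delta^{-1}\p_kP_\nu\psi$ is an average of translates of $\psi_\nu$, and $\nu\phi_\nu=\sum_kV^k_k$. Since $V_k\psi_\alpha=\psi_kV_\alpha+(V\wedge\psi)_{k\alpha}$,
$$\nu\phi_\nu\Gamma(d\bar\phi_{(\nu)})\psi=\sum_k\Big(\Gamma(\psi_kd\bar\phi_{(\nu)})V^k+\Gamma(d\bar\phi_{(\nu)})N(V^k,\psi)\Big).$$
The same holds with $\phi$ and $V$ conjugated. The first term belongs to $L_\nu$. The second belongs to $f$, by \eqref{Ns} and $\|\chi\|_{L^2L^\infty}\ls\epsilon$. The $DU^2$ bound follows from $\|\psi_\nu\|_{V^2}\ls\epsilon\nu c_\nu$.
\end{proof}

\bigskip
\noindent\textbf{Estimates for $\|\psi\|_{U^2}$ and $\|\psi_\lambda\|_{U^2}$ in \eqref{E}}
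\bigskip

Let $\Xi$ denote any constant linear combination of the components of $\Theta$, $A\psi$ and their conjugates. Transposing $\D_A\psi=\Theta I$ gives
\begin{equation}\label{dt}
\p_t\psi=-\p_j\psi\,\Gamma^j+\Xi .
\end{equation}
Hence $N(\psi,D_\alpha\psi)=N(\psi,\nabla\psi)+\psi\Xi$, schematically. Since $J_\beta=\im(\bar\Theta\psi_\beta+\bar\psi\cdot D_\beta\psi)$, we get $\Theta=\psi N(\psi,\nabla\psi)+\psi^2\Xi$. By \eqref{tame}, \eqref{NN}, Lemma \ref{conn} and absorption,
\begin{equation}\label{Xi}
\|\Xi\|_{\LL\cap\HH^2_-\cap L^{4/3}L^\infty}+\|\psi^2\Xi\|_{L^1L^2\cap\HH^1_-}\ls\epsilon^3 .
\end{equation}

We now modify $\psi$ to expose a second null form. With $a=\re\psi$ and $b=\im\psi$, let
$$\mathbf F=\tfrac12\big(a\Gamma(b)-b\Gamma(a)\big)=F_{0j}\Gamma^j-F_{12}\Gamma^1\Gamma^2,\qquad r=\tfrac{i\iota}2\mathbf F\psi,\qquad Z=\psi+r .$$
Because $dF=0$, we have $\D\mathbf F=\Gamma(J)$. Also $2J\cdot\psi=\Gamma(\psi)J+\Gamma(J)\psi$. Therefore
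$$\D_AZ=\tfrac{i\iota}2\big(\Gamma^\alpha\mathbf FD_\alpha\psi-\Gamma(\psi)J\big).$$
From \eqref{cl},
$$\Gamma^\alpha\mathbf F=2a^\alpha\Gamma(b)-2b^\alpha\Gamma(a)+\tfrac12\big(\Gamma(a)b-\Gamma(b)a\big)\Gamma^\alpha .$$
Moreover $a^\alpha D_\alpha\psi_\beta=a\cdot D_\beta\psi$, and likewise for $b$. Allowing $\Gamma(\psi)$ to stand for $\Gamma(a)$ or $\Gamma(b)$, we conclude that
\begin{equation}\label{Z}
\D_AZ=\Gamma(\psi)N(\psi,\nabla\psi)+\psi^2\Xi .
\end{equation}

Use \eqref{tame}, \eqref{NN}, \eqref{Xi} and the identity $\D r=\D_AZ-\Theta-i\Gamma(A)r$. They give
\begin{equation}\label{r}
\|r\|_{\HH^2\cap\HH^\infty\cap L^{4/3}L^\infty}+\|r\|_{\LL\cap L^\infty L^2}+\|\D r\|_{\LL\cap\HH^2_-}+\|Ar\|_{\HH^1}\ls\epsilon^3 .
\end{equation}
Square summing over unit time intervals, we find $\|r\|_{U^2}\ls\epsilon^3$ and $\|r_\lambda\|_{U^2}\ls\epsilon^3\lambda c_\lambda$ for $\lambda\ge1$.

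Since $|\la\Gamma(\psi)N,w\ra|\ls|N|\N_*(w)$, the right side of \eqref{Z} is $O(\epsilon^3)$ in $DU^2$. By \eqref{mag},
\begin{equation}\label{U0}
\|Z\|_{U^2}+\|\psi\|_{U^2}\ls\epsilon_*+\epsilon^3,\qquad\|\D Z\|_{DU^2}\ls\epsilon^3 .
\end{equation}

For $\lambda\ge1$, write
\begin{equation}\label{Zl}
\D_AZ_\lambda=P_\lambda f_1+f_2+f_3,\qquad f_2=P_\lambda(\psi^2\Xi),\qquad f_3=-i[P_\lambda,\Gamma(A)]Z .
\end{equation}
Here $f_1$ collects the dyadic terms of $\Gamma(\psi)N(\psi,\nabla\psi)$ whose largest frequency is $\gtrsim\lambda$. If that frequency is carried by $\Gamma(\psi)$, we use \eqref{pl} to move it away from the test function. In all cases,
\begin{equation}\label{f1}
|\la f_1,w\ra|\ls G_1\N_*(w),\qquad G_1=\sum_{\nu\gtrsim\lambda}\big(\nu\N_*(\psi_\nu)+\N_*(\nabla\psi_\nu)\big).
\end{equation}
By \eqref{Ns}, \eqref{Xi}, \eqref{r} and Lemma \ref{comm},
\begin{equation}\label{fs}
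\epsilon\|G_1\|_{\LL}+\|f_2\|_{L^1L^2}\ls\epsilon^3\lambda c_\lambda,\qquad\|f_3\|_{DU^2}\ls\epsilon^3c_\lambda .
\end{equation}
Now \eqref{mag} and \eqref{Ns} give $\|\psi_\lambda\|_{U^2}\ls(\epsilon_*+\epsilon^3)\lambda c_\lambda$. Together with \eqref{U0}, this proves \eqref{imp} for the first line of \eqref{E}.

\section{Energy Estimates}

It remains to improve the last two lines of \eqref{E}. We first check that Theorem \ref{fol} applies.

\begin{lem}\label{adapt}
For every dyadic $\lambda$, the field $Z_\lambda$ is $(\max(1,\lambda),C\epsilon c_\lambda)$-adapted.
\end{lem}
\begin{proof}
For $\lambda<1$, use \eqref{U0}, with zero connection and $f=0$. For $\lambda\ge1$, use \eqref{Zl} with $f'=f_3$. By \eqref{f1}, \eqref{Ns} and Cauchy--Schwarz,
$$|\la P_\lambda f_1,w\ra|\ls\epsilon(K_\lambda*G_1^2)^{1/2}\big(d(K_\lambda*q_*)\cdot j[w]\big)^{1/2}.$$
For $f_2$, take the time function $\|f_2\|_{L^1L^2}^{-1}\int_0^t\|f_2\|_{L^2}$. In view of \eqref{fs}, condition \eqref{ad} holds for a fixed multiple of the sum of these two time functions.

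It remains to bound $\|r_\lambda\|_\F$. Let $q$ be standard. The region $\p_tq\le2$ contributes $O(\|r_\lambda\|_{\LL}^2)$ to the flux. Elsewhere, use \eqref{tl} and $|r_\lambda|\ls\epsilon^2\sum_{\nu\gtrsim\lambda}K_\lambda*|\psi_\nu|$. Hence $\|r_\lambda\|_\F\ls\epsilon^3c_\lambda$.
\end{proof}

\begin{lem}\label{energy}
Let $\lambda\ge1$, and let $Q$ be a time function with $0\le Q\le1$, $|\nabla Q|\le\lambda$ and $|\nabla Q|\,dq_*\ls dQ$. Then
$$\mathcal I:=\iint dQ\cdot j[\psi_\lambda]\ls(\epsilon_*^2+\epsilon^4)c_\lambda^2 .$$
\end{lem}
\begin{proof}
Write $v=\psi_\lambda$, $a=\psi_{\le2^{-10}\lambda}$ and $u=\psi-a$. Let $a',a''$ denote arbitrary translates of $a$, $\nabla a$, $u$ or $\lambda u$. The third line of \eqref{E}, together with \eqref{env} and \eqref{Ns}, gives
\begin{equation}\label{aa}
\|a'\|_{L^\infty}\ls\epsilon,\qquad\|\N(a',u)\|_{\LL}+\|\N(a',v)\|_{\LL}\ls\epsilon^2c_\lambda .
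\end{equation}
We have $\D_Av=\Theta_\lambda-i[P_\lambda,\Gamma(A)]\psi$. Multiplying \eqref{en} by $1-Q$ gives
\begin{equation}\label{I}
\mathcal I\le\epsilon_*^2c_\lambda^2+2\re\iint(1-Q)\Big(\Theta_\lambda\bar v_0-i\la[P_\lambda,\Gamma(A)]\psi,v\ra\Big).
\end{equation}

\emph{The commutator.} Apply Lemma \ref{comm}. The remainder $f$ contributes $O(\epsilon^4c_\lambda^2)$. In each term $\la\Gamma(C)z,v\ra$, replace $\psi$ by $Z$ in both factors. By \eqref{r} and $\|C\|_{L^2L^\infty}\ls\epsilon^2$, the error is $O(\epsilon^6c_\nu c_\lambda)$. Lemma \ref{adapt} and Theorem \ref{fol}(a), with $h=1$ and $h=Q$, bound the resulting integral by $C\nu\epsilon^4c_\nu c_\lambda$. Multiply by $\nu^{-1}$ and sum. The total is $O(\epsilon^4c_\lambda^2)$.

\emph{The quasilinear term.} Let $R^\alpha=i\iota F^{\alpha\beta}\psi_\beta$, so that $\Theta=-\p_\alpha R^\alpha-iA_\alpha R^\alpha$. The last term is $O(\epsilon^5)$ in $\HH^1$, by \eqref{NN} and Lemma \ref{conn}. Integrate the other term by parts; the boundary terms are controlled by $\|R\|_{\HH^\infty}\ls\epsilon^3$. Up to $O(\epsilon^4c_\lambda^2)$, what remains of the integral in \eqref{I} is
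$$2\re\iint R_\lambda^\alpha\bar w_\alpha,\qquad w=(1-Q)\,dv_0-v_0\,dQ .$$

Let $\Upsilon$ be the symmetric real four-linear form with $\Upsilon(\psi,\psi,\psi,\psi)=-\frac\iota4F_{\alpha\beta}F^{\alpha\beta}$. Then $\re(R^\alpha\bar w_\alpha)=4\Upsilon(\psi,\psi,\psi,w)$. By \eqref{pl},
\begin{equation}\label{Up}
|\Upsilon(a',a'',z,w)|\ls\N(a',z)\N(a'',w)+\N(a'',z)\N(a',w).
\end{equation}
Define $H(z,w)=12\Upsilon(a,a,z,w)$ and $\rho(w)=\re(R_\lambda^\alpha\bar w_\alpha)-H(v,w)$.

Expand $\psi=a+u$ in $R$. The term cubic in $a$ is removed by $P_\lambda$. The term linear in $u$ differs from $H(v,w)$ by a commutator with $P_\lambda$. The other terms contain $u$ twice. Hence
\begin{equation}\label{rho}
\rho(w)\ \text{ is an average of terms }\ \lambda^{-1}\Upsilon(a',a'',u^y,w).
\end{equation}

We need three further facts. First, \eqref{sys} and Lemma \ref{conn} give
\begin{equation}\label{curl}
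\|dv_0-\p_tv\|_{\LL}\ls\epsilon^3c_\lambda .
\end{equation}
Second, let $v'=v_0\,dQ-\p_tQ\,v$. Since $j^0[v]=|v|^2$ and $j^k[v]=-2\re(\bar v_0v_k)$,
\begin{equation}\label{vp}
\p_tQ\,(dQ\cdot j[v])=(dQ\cdot dQ)|v_0|^2+|v'|^2\ge|v'|^2 .
\end{equation}
Third,
\begin{equation}\label{abs}
\p_tQ\,\N(a,v)^2\ls\epsilon^2\,dQ\cdot j[v].
\end{equation}
On the set $\mathcal U=\{\p_tQ\le2|\nabla Q|\}$, this follows from \eqref{Ns} and the hypothesis on $Q$. Off $\mathcal U$ it follows from \eqref{tl}.

\emph{The principal part.} By \eqref{aa} and \eqref{curl}, we may replace $dv_0$ by $\p_tv$ in $\iint H(v,w)$. Now
$$2H(v,\p_tv)=\p_t\big(H(v,v)\big)-24\Upsilon(\p_ta,a,v,v).$$
The last term is $O(\epsilon^4c_\lambda^2)$ in $L^1_{t,x}$, by \eqref{dt}, \eqref{Xi}, \eqref{aa} and \eqref{Up}. Integrating the first term by parts, we obtain
$$2\iint H(v,w)=-\iint\big(\p_tQ\,H(v,v)+2H(v,v')\big)+O(\epsilon^4c_\lambda^2).$$
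By \eqref{Up}, \eqref{vp} and \eqref{abs}, the integrand on the right is bounded by a constant times
$$\p_tQ\,\N(a,v)^2+\epsilon\,\N(a,v)|v'|\ls\epsilon^2\,dQ\cdot j[v].$$
So the principal part is $O(\epsilon^2\mathcal I+\epsilon^4c_\lambda^2)$.

\emph{The remainder.} By \eqref{curl}, \eqref{dt}, \eqref{Xi} and \eqref{aa},
$$\|\N(a',dv_0)\|_{\LL}\ls\lambda\epsilon^2c_\lambda .$$
On $\mathcal U$ we have $\p_tQ\le2\lambda$. So \eqref{aa} and \eqref{vp} give
$$\|\N(a',v_0\,dQ)\|_{L^2(\mathcal U)}\ls\lambda\epsilon^2c_\lambda+\epsilon\lambda^{1/2}\mathcal I^{1/2}.$$
By \eqref{rho}, \eqref{Up} and \eqref{aa}, these parts of $w$ contribute $O(\epsilon^4c_\lambda^2+\epsilon^3c_\lambda\mathcal I^{1/2})$ to $\iint\rho(w)$. Off $\mathcal U$, use \eqref{tl} and the fact that $Q/\lambda$ is standard:
\begin{align*}
\iint_{\mathcal U^c}|\rho(v_0\,dQ)|&\ls\lambda^{-1}\epsilon^2\sup_y\iint_{\mathcal U^c}\p_tQ\,|u^y||v|\\
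&\ls\epsilon^2\|u\|_\F\,\mathcal I^{1/2}\ls\epsilon^3c_\lambda\mathcal I^{1/2}.
\end{align*}

Altogether,
$$\mathcal I\ls(\epsilon_*^2+\epsilon^4)c_\lambda^2+\epsilon^2\mathcal I+\epsilon^3c_\lambda\mathcal I^{1/2}.$$
Since $\mathcal I$ is finite, the lemma follows.
\end{proof}

If $q$ is standard, then $Q=(q+q_*)/2$ satisfies the hypotheses of Lemma \ref{energy}. Therefore
$$\|\psi_\lambda\|_\F\ls(\epsilon_*+\epsilon^2)c_\lambda .$$

Finally, let $1\le\mu\le\lambda$ and $y\in\R^2$. Apply Theorem \ref{fol}(b) to $Z_\mu^y$, with $h=q_*$. It provides a function $Q$ that satisfies the hypotheses of Lemma \ref{energy} and $j[Z_\mu^y]\ls(\epsilon\mu c_\mu)^2dQ$. Also $\|r_\mu\|_{L^2L^\infty}\ls\epsilon^3\mu c_\mu$ by \eqref{r}. Hence
$$\|\N(\psi_\mu^y,\psi_\lambda)\|_{\LL}\ls\epsilon(\epsilon_*+\epsilon^2)\mu c_\mu c_\lambda .$$
This establishes \eqref{imp}, and with it Theorems \ref{apriori} and \ref{main}.

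\end{document}
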